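\documentclass[10pt]{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\HH}{\mathbb H}
\newcommand{\EE}{\mathbb E}
\newcommand{\KK}{\mathcal K}
\newcommand{\MM}{\mathcal M}
\newcommand{\PP}{\mathcal P}
\newcommand{\RR}{\mathcal R}
\newcommand{\T}{\mathsf T}
\newcommand{\one}{\mathbf 1}
\newcommand{\y}{\mathbf y}
\newcommand{\cl}{\operatorname{cl}}
\newcommand{\area}{\operatorname{area}}
\newcommand{\eps}{\epsilon}

\begin{document}

\title[Mixing outside a set of dimension zero]{Mixing outside a set of times of dimension zero for interval exchange transformations and translation flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

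\begin{abstract}
We prove that a typical interval exchange transformation which is not a rotation is mixing outside a set of times having $N^{o(1)}$ elements up to time $N$. The same holds in almost every direction on every translation surface without an affine circle factor. On each such surface, almost every directional flow is also mixing along any prescribed sequence of times that grows at least like a large enough power.
\end{abstract}

\maketitle

\section{Introduction}

Let $\pi$ be an irreducible permutation of $\{1,\dots,d\}$ and let $\lambda\in\R^d_+$. The {\it interval exchange transformation} (i.e.t.) $\T_\lambda$ cuts an interval $I$ into pieces of lengths $\lambda_1,\dots,\lambda_d$ and translates them into the order given by $\pi$. It preserves the normalized Lebesgue measure $m$. We call $\pi$ a {\it rotation} if $\pi(i)-i$ is constant modulo $d$.

Almost every i.e.t. is ergodic \cite{M}, \cite{V1}, and none is mixing \cite{Ka}. Avila and Forni \cite{AF}, completing work of Katok--Stepin \cite{KS} and Veech \cite{V2}, proved that $\T_\lambda$ is weakly mixing for almost every $\lambda$ unless $\pi$ is a rotation. So mixing fails along a set of times which is infinite and has density zero. This leaves two questions: how large is this set, and can it contain times chosen in advance?

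The best answer to the first question known to us comes from the quantitative weak mixing theorem of Avila, Forni and Safaee \cite{AFS}. It bounds the number of $n\le N$ at which a correlation exceeds a given threshold by $O(N^{1-\alpha})$ for some $\alpha>0$, with only a logarithmic saving in genus one. We reduce the exponent to zero. Call $Z\subset\R$ {\it thin} if, for every $a>0$ and all large $T$, the set $Z\cap[-T,T]$ can be covered by at most $T^a$ intervals of length one.

\begin{thmA}
Let $\pi$ be irreducible and not a rotation. For almost every $\lambda$ there is a thin set $Z\subset\Z$ such that, for all measurable sets $A$ and $B$,
\[
m(\T_\lambda^{-n}A\cap B)\to m(A)m(B)\quad\text{as } |n|\to\infty,\ n\notin Z.
\]
\end{thmA}

A result of this kind was known for Chacon's transformation \cite{PP}. We note two consequences.

By a theorem of Blum and Hanson \cite{BH}, mixing is equivalent to the mean ergodic theorem along all strictly increasing sequences $(n_k)$. A typical i.e.t. satisfies the mean ergodic theorem along {\it all such sequences of polynomial growth}. Indeed, only $K^{1+o(1)}$ of the differences $n_k-n_l$ with $k,l\le K$ lie in $Z$.

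A typical i.e.t. also has singular spectrum \cite{V2}, so its pairwise independent self-joinings are independent \cite{H}. It is therefore mixing of all orders along times whose differences tend to infinity outside $Z$.

\subsection{Translation flows}

Let $M$ be a closed connected translation surface, with flat coordinates $x_1,x_2$. Let $U^\theta_t$ be the unitary group on $L^2(M)$ defined by the unit speed flow in direction $\theta$. Put $e(x)=e^{2\pi ix}$.

If a constant form $\xi=\xi_1dx_1+\xi_2dx_2$ has integer periods, then $x\mapsto\int^x\xi$ is an affine map to $\R/\Z$. The {\it character} $e(\int^x\xi)$ is then an eigenfunction in every direction. Let $\KK\subset L^2(M)$ be the closed span of the characters, constants included.

Weak mixing in almost every direction was proved for typical surfaces of higher genus in \cite{AF}, and with a rate in \cite{BS}, \cite{F2}. Avila and Delecroix \cite{AD} treated non-arithmetic Veech surfaces. Arana-Herrera, Chaika and Forni \cite{ACF} showed that it holds exactly when $\KK$ consists of the constants, and determined the rational billiards for which this is the case. The next theorem sharpens their result and does not use it.

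\begin{thmB}
Let $M$ be any translation surface. For almost every $\theta$ there is a thin set $Z\subset\R$ such that $U^\theta_t\to0$ weakly on $\KK^\perp$ as $|t|\to\infty$, $t\notin Z$.
\end{thmB}

Suppose that $\sum t_k^{-b}<\infty$ for some $b<1$. By the Borel--Cantelli lemma, for almost every $s$ the sequence $st_k$ eventually avoids $Z$. Thus a typical flow in a stratum of higher genus, with area not normalized, is mixing along the squares.

On a given surface one cannot vary the speed, and the second question requires a separate argument.

\begin{thmC}
For each $g$ there is $\vartheta=\vartheta(g)>0$ with the following property. Let $M$ be any translation surface of genus $g$, and let $t_k>0$ satisfy $\sum t_k^{-\vartheta}<\infty$. Then for almost every $\theta$, $U^\theta_{t_k}\to0$ weakly on $\KK^\perp$.
\end{thmC}

One may take $t_k=2^k$, or $t_k=k^D$ with $D$ large. Every divergent sequence has a subsequence to which the theorem applies. Hence, with no exceptional times,
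\[
\lim_{t\to\infty}\int_0^{2\pi}|\langle U^\theta_tf,h\rangle|\,d\theta=0,\qquad f\in\KK^\perp,\ h\in L^2(M).
\]
Mixing along subsequences of prescribed times was used by Chaika and Hubert \cite{CH}, who obtained it by moving $M$ in its $\mathrm{SL}(2,\R)$-orbit.

Theorem \ref{ietH} gives the analogue of Theorem C for the permutations that were open before \cite{AF}. We do not prove that analogue for the other permutations, and none of our theorems gives a rate of decay.

\subsection{Exclusion of spectral mass}

Weak mixing says that spectral measures have no atoms. We show that at most scales they do not even resemble atomic measures, and that this forces their Fourier transforms to be small outside a thin set.

By a finite-scale form of Veech's criterion \cite{V2}, an approximate atom produces an integer cohomology class close to the tautological plane. We do not exclude such classes. Instead we attach an approximate character to each of them, and show that together they carry little $L^2$ mass at most scales. The expansion comes from Forni's variational formulas \cite{F1}, applied to the same rational subbundle as in \cite{ACF}.

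For Theorem C we write the correlation at time $t$ as an average of correlations in one nearby direction, at shorter times that depend on $\theta$. We prove that these times have a distribution of positive dimension, so that they rarely meet a thin set.

\subsection{Outline}

After the background in \S\ref{back}, we prove the abstract criterion in \S\ref{diff}. The main estimate on approximate characters is in \S\ref{res}. Theorems B, C and A are proved in \S\ref{flows}, \S\ref{times} and \S\ref{iets}, in that order.

\section{Background}\label{back}

\subsection{Translation surfaces}

On a torus $\KK=L^2(M)$, so until \S\ref{iets} we fix $M$ of genus $g\ge2$ and area one. The letter $C$ denotes constants that depend only on $M$, unless we say otherwise. Norms without a subscript are those of $L^2$ or $\ell^2$.

For $v\in\R^2$ let $\phi_v$ be the time one map of the flow with velocity $v$. Put $v_r=(r,1)$. We have
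\begin{equation}\label{tri}
\area\{x:\phi_w\phi_vx\ne\phi_{v+w}x\}\le C|v\wedge w|.
\end{equation}
Indeed, the two points agree unless $x$ is joined to a cone point by a segment whose holonomy lies in the triangle with vertices $0,v,v+w$.

\subsection{The Teichm\"uller disk}

Let $\HH$ be the upper half plane with curvature $-1$. For $z=r+iy\in\HH$, let $M_z$ be $M$ with the flat metric
\[
|v|_z^2=y^{-1}(v_1-rv_2)^2+yv_2^2.
\]
If $y=\tau^{-2}$, then $\tau(x_1-rx_2)$ and $x_2/\tau$ are orthonormal coordinates on $M_z$. Let $\delta(z)$ be the minimum of $1/2$ and the lengths of the saddle connections of $M_z$.

Let $\|\cdot\|_z$ be the Hodge norm on $H^1(M,\R)$, that is, the $L^2$ norm of the harmonic representative on $M_z$. The same symbol denotes the induced norms on homology and on exterior powers. Poincar\'e duality is an isometry. The logarithms of $|v|_z$, of $\delta(z)$ and of the norm of a class are $\frac12$-Lipschitz in $z$.

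Let $\Lambda=H^1(M,\Z)$. Let $E$ be the {\it tautological plane}, spanned by $dx_1$ and $dx_2$, and let $E^0$ be its symplectic complement. These two spaces are orthogonal for every $z$. We write
\[
c=\xi_c+c^0,\qquad \xi_c\in E,\quad c^0\in E^0,
\]
and regard elements of $E$ as constant forms.

Put $\delta=\delta(z)$. A Delaunay triangulation of $M_z$ has a fixed number of triangles, each of circumradius at most $C/\delta$ \cite{MS}. Choose one, together with a spanning tree of its dual graph, measurably in $z$. Fix a cone point $p$. Following the tree gives, for almost every $x$, a path $\gamma_{z,x}$ from $p$ to $x$ of length at most $C/\delta$. The edges outside the tree give loops of length at most $C/\delta$ which generate $H_1(M,\Z)$. We call them the {\it basic loops}.

Every closed curve $\gamma$ satisfies
\begin{equation}\label{len}
\|\gamma\|_z\le C(1+\operatorname{length}_z(\gamma)/\delta).
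\end{equation}
To see this, note that an arc of length $\delta/100$ lies in the concentric half of an embedded flat disk or cone. On that half, the primitive of a harmonic form of norm one has bounded oscillation.

Applying \eqref{len} to the basic loops, we find that every non-zero integer class has norm at least $\delta^2/C$. This holds in cohomology and, by duality, in homology.

\subsection{Growth of the Hodge norm}

For a non-zero vector $w$ in an exterior power of homology or cohomology, the function $\log\|w\|_z$ is real analytic and {\it subharmonic}. Indeed, $\log\|w\|$ is convex on the symmetric space of Euclidean norms, the Siegel space is totally geodesic in it, and the period map of a Teichm\"uller disk is harmonic.

Fix a smooth radial probability kernel $P$ on $\HH$, positive exactly on the open unit ball. Put
\[
\kappa_\eps(z)=\inf\big(\{1\}\cup\{(P*\Delta\log\|c^0\|_\cdot)(z):c\in\Lambda,\ 0<\|c^0\|_z\le\eps\}\big).
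\]
This is non-negative and non-increasing in $\eps$.

\begin{lemma}\label{generic}
For every $\nu>0$ there are $\delta_1,\kappa,\eps>0$ such that, for almost every $r$, the set of $s\ge0$ with $\delta(r+ie^{-s})\ge\delta_1$ and $\kappa_\eps(r+ie^{-s})\ge\kappa$ has lower density at least $1-\nu$.
\end{lemma}

\begin{proof}
We use the following four results.
\begin{enumerate}
\item The $\mathrm{SL}(2,\R)$-orbit closure $\MM$ of $M$ is an affine invariant submanifold, with an ergodic affine probability measure $\mu$ \cite{EM}, \cite{EMM}. In almost every direction the Teichm\"uller ray from $M$ equidistributes for $\mu$ \cite{CE}.
\item Let $V\subset H^1$ be the direct sum of the projection of $T\MM$ to absolute cohomology and of its Galois conjugates. It contains $E$, it is defined over $\mathbb Q$, and its symplectic complement $V'$ is Hodge orthogonal to it; see \cite{W} and \cite[\S4.2]{EFW}.
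\item On each non-zero summand of $V^0=V\cap E^0$, the algebraic hull of the Kontsevich--Zorich cocycle is the full symplectic group \cite[Theorem 1.2]{EFW}.
\item If $\Delta\log\|v\|$ vanishes at $z$, then $v$ lies in the kernel of the second fundamental form of the Hodge bundle at $z$. The norm of any vector in that kernel has zero derivative at $z$ \cite{F1}, \cite{FM}.
\end{enumerate}

By (2), the $V'$-component of $c\in\Lambda$ has bounded denominator and norm at most $\|c^0\|_z$. So if $\delta(z)\ge\delta_1$ and $\|c^0\|_z$ is small in terms of $\delta_1$, then $c^0\in V^0$.

For $Y\in\MM$, let $K(Y)$ be the minimum over unit vectors $v\in V^0$ of $P*\Delta\log\|v\|$, computed at $Y$ on its Teichm\"uller disk. Set $K=1$ if $V^0=0$. This function is continuous on the regular part of $\MM$, which is open and has full measure.

Let $F(Y)$ consist of the $v\in V^0$ that lie in the kernel in (4) at every point of the disk of $Y$. By analyticity, $K(Y)=0$ implies $F(Y)\ne0$. Now $F$ is a measurable invariant subbundle with an invariant Euclidean norm, and so is its projection to each summand of $V^0$. By (3) these projections vanish. Hence $K>0$ almost everywhere.

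Choose $\kappa,\delta_1$ so that the open set $\{K>\kappa,\ \delta>\delta_1\}$ has measure greater than $1-\nu$. The ray $r+ie^{-s}$ is asymptotic to the ray from $i$ to $r$, so (1) gives the result.
\end{proof}

\section{Diffuse measures}\label{diff}

Let $\sigma$ be a measure on $\R$ of mass at most one. An interval $J=(\omega_J-1/T,\omega_J+1/T)$ is a {\it $(T,\eta)$-cluster} if
\[
\int_J|\omega-\omega_J|^2d\sigma(\omega)\le\eta^2T^{-2}\sigma(J).
\]
Let $\cl(T,\eta)$ be the supremum of the masses of finite disjoint unions of $(T,\eta)$-clusters. We call $\sigma$ {\it diffuse} if for every $\nu>0$ there is $\eta\in(0,1)$ such that $\{s\ge0:\cl(e^s,\eta)>\nu\}$ has upper density at most $\nu$.

The next theorem is a qualitative relative of the flattening estimates of Tsujii \cite{Ts} and Khalil \cite{Kh}. Its proof compares two times with two frequencies, as in the use of Dolgopyat's method in \cite{DJ}.

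\begin{thm}\label{crit}
Let $\sigma$ be diffuse and let $a,\eps>0$. For all large $N$, uniformly in $G$ with $\|G\|_{L^2(\sigma)}\le1$, the set
\[
\Big\{u\in[-2^N,2^N]:\Big|\int G(\omega)e(u\omega)\,d\sigma\Big|\ge\eps\Big\}
\]
can be covered by at most $2^{aN}$ intervals of length one.
\end{thm}

By Borel's theorem on normal numbers and Fubini's theorem, we can fix $\omega_0$ so that $2^n(\omega-\omega_0)$ is equidistributed modulo one for $\sigma$-almost every $\omega$. Let $\PP_n$ be the partition of $\R$ by the points of $\omega_0+2^{-n}\Z$. Let $V_n$ be $4^n$ times the conditional variance of $\omega$ given $\PP_n$.

\begin{lemma}\label{var}
If $\sigma$ is diffuse, then
\[
\lim_{\eta'\to0}\limsup_{N\to\infty}\frac1N\sum_{n=1}^N\sigma\{V_n<\eta'\}=0.
\]
\end{lemma}

\begin{proof}
Given a small $\nu$, take $\eta$ as in the definition and put $\eta'=\eta^2\nu^2/8$. Consider the intervals of $\PP_n$ on which $V_n<\eta'$. By Chebyshev's inequality, each has at least half of its mass at distance less than $\nu2^{-n-1}$ from its barycenter.

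If the barycenter is within $\nu2^{-n}$ of an endpoint, half of the mass is within $2\nu2^{-n}$ of that endpoint. By the choice of $\omega_0$, these intervals contribute at most $8\nu$ to the upper limit.

The other barycenters are the centers of disjoint $(T,\eta)$-clusters, for every $T\in[2^n/\nu,2^{n+1}/\nu]$. The corresponding intervals have total mass at most $2\cl(T,\eta)$ for each such $T$. They contribute at most $4\nu$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{crit}]
Suppose that the conclusion fails for some $G$ and some large $N$. Then the set contains more than $2^{aN}$ points with mutual distances greater than $1/2$. Let $\beta$ be the uniform probability on these points, and put
\[
b_n(u)=\beta\{u':|u'-u|\le2^{n-2}\}.
\]
On the support of $\beta$ we have $b_1\le2^{-aN}$ and $b_{N+3}=1$.

For $2\le n\le N+3$, choose $u$ according to $\beta$. Then choose $u'$ according to $\beta$ conditioned on $|u'-u|\le2^{n-2}$. Let
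\[
p_n=\EE(1-b_{n-1}/b_n),
\]
which is the probability that $|u'-u|>2^{n-3}$.

The integral of $d\beta/b_n$ over an interval of length $2^{n-2}$ is at most one. It follows that the law of $u'$ is at most $2\beta$, and that $\EE(b_n/b_{n-1})\le4$. Since $\log x\le\sqrt{x-1}$ for $x\ge1$, the Cauchy--Schwarz inequality gives $\EE\log(b_n/b_{n-1})\le2\sqrt{p_n}$. Summing over $n$ and using Cauchy--Schwarz again, we get
\begin{equation}\label{branch}
\sum_np_n\ge a^2N/10.
\end{equation}

Put $e_u(\omega)=e(u\omega)$, and let $G_n(u)$ be the conditional expectation of $Ge_u$ given $\PP_n$. Fix an integer $K$ and put $D_n(u)=\|G_{n+K}(u)-G_n(u)\|$. Martingale differences are orthogonal, so $\sum_nD_n(u)^2\le K$.

Let $h=u'-u$. The oscillation of $e_h$ on an interval of $\PP_{n+K}$ is at most $2^{1-K}$. Hence $\|G_{n+K}(u')-e_hG_{n+K}(u)\|\le2^{1-K}$, and
\begin{equation}\label{upper}
\|G_n(u')-e_hG_n(u)\|\le D_n(u)+D_n(u')+2^{1-K}.
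\end{equation}

By Lemma \ref{var} there is $\eta'>0$, independent of $N$ and $G$, such that $\sigma\{V_n<\eta'\}\le\eps^2/4$ for all but $a^2N/20$ of our indices $n$. Take an index with this property. From $\int|G_n(u)|\,d\sigma\ge\eps$ and $\|G_n(u)\|\le1$ we obtain
\[
\int_{V_n\ge\eta'}|G_n(u)|^2d\sigma\ge\eps^2/4.
\]
If $|h|>2^{n-3}$, then $|e_h(\omega)-e_h(\omega')|\ge2^{n-1}|\omega-\omega'|$ on each interval of $\PP_n$. Both $G_n(u)$ and $G_n(u')$ are constant on such an interval, so
\[
\|G_n(u')-e_hG_n(u)\|^2\ge\frac14\int|G_n(u)|^2V_n\,d\sigma\ge\eta'\eps^2/16.
\]
Combine this with \eqref{upper}, take expectations, and sum using \eqref{branch}. The result is
\[
a^2\eta'\eps^2N/320\le9K+12(N+2)4^{-K}.
\]
This is false if $K$ is chosen large and then $N$ is large.
\end{proof}

\begin{cor}\label{thin}
Let $U_t$, with $t\in\R$ or $t\in\Z$, be a continuous unitary group. Suppose that a sequence of vectors $f_i$ of norm at most one has dense span, and that their spectral measures are diffuse. (For $t\in\Z$ we regard these as measures on $[0,1)$.) Then $U_t\to0$ weakly as $|t|\to\infty$ outside a thin set.
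\end{cor}

\begin{proof}
Let $Z_k$ be the set of $t$ such that $|\langle U_tf_i,f_j\rangle|\ge1/k$ for some $i,j\le k$. These sets increase with $k$, and they are thin by Theorem \ref{crit}. Choose $T_k\uparrow\infty$ so that $Z_k\cap[-T,T]$ is covered by $T^{1/k}$ unit intervals for $T\ge T_k$. Then $Z=\bigcup_k(Z_k\setminus[-T_k,T_k])$ is as required.
\end{proof}

\section{Exclusion of resonances}\label{res}

\subsection{Approximate characters}

For $c\in\Lambda$ put
\[
\chi_{c,z}(x)=e\Big(\int_{\gamma_{z,x}}\xi_c\Big),\qquad \Lambda(z,\eps)=\{c\in\Lambda:\|c^0\|_z\le\eps\}.
\]
If $c\in E$, then $\chi_{c,z}$ is a character. In general, $\xi_c(\gamma)=-c^0(\gamma)$ modulo one on closed curves. Hence
\begin{align}
\chi_{c,z}(\phi_vx)&=e(\xi_c\cdot v)\,\chi_{c,z}(x)\,e(c^0(\gamma(x))),\label{move}\\
\chi_{c,z'}(x)&=\chi_{c,z}(x)\,e(c^0(\gamma'(x)))\qquad\text{if } d(z,z')\le1.\label{change}
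\end{align}
Here $\gamma(x)$ and $\gamma'(x)$ are closed curves that do not depend on $c$. Their lengths in $M_z$ are at most $C/\delta(z)+|v|_z$ and $C/\delta(z)$ respectively.

\begin{lemma}\label{sieve}
There is $B\ge1$ with the following properties. Let $\delta=\delta(z)$ and $\eps\le\delta^B$, and let $(a_c)$ be finitely supported in $\Lambda(z,\eps)$.
\begin{enumerate}
\item If $R\ge1$ and $\gamma(x)$ is a measurable family of closed curves of length at most $R/\delta$ in $M_z$, then
\[
\Big\|\sum a_c\chi_{c,z}\cdot\big(e(c^0(\gamma))-1\big)\Big\|\le\eps(R/\delta)^B\|a\|.
\]
\item We have $\frac12\|a\|\le\|\sum a_c\chi_{c,z}\|\le2\|a\|$.
\end{enumerate}
\end{lemma}

\begin{proof}
We work in orthonormal coordinates on $M_z$. Since $\delta\le1/2$, constants can be absorbed into powers of $1/\delta$. If $B$ is large, the frequencies $\xi_c$ of distinct classes in $\Lambda(z,\eps)$ are $\rho$-separated, with $\rho=\delta^2/C$.

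Fix a Schwartz function $\psi\ge0$ on $\R^2$ with integral one, with $\psi(0)>0$, and with Fourier transform supported in the open unit ball. For $\psi_\rho(v)=\rho^2\psi(\rho v)$ we have
\begin{equation}\label{planch}
\int\Big|\sum a_ce(\xi_c\cdot v)\Big|^2\psi_\rho(v)\,dv=\|a\|^2.
\end{equation}
The holonomy of $\gamma_{z,x}$ maps each triangle isometrically into the ball of radius $C/\delta$. After decreasing $\rho$ by a constant factor, $\psi_\rho\ge\rho^2/C$ on that ball. This gives the crude bound
\[
\Big\|\sum a_c\chi_{c,z}\Big\|\le C\rho^{-1}\|a\|.
\]

By \eqref{len}, the curves in (1) have norm at most $CR\delta^{-2}$. So they represent at most $(CR\delta^{-4})^{2g}$ homology classes. For each class $\gamma$, apply the crude bound to the coefficients $a_c(e(c^0(\gamma))-1)$, whose moduli are at most $C\eps R\delta^{-2}|a_c|$. Summing over the classes proves (1), with some exponent $B_0$.

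For (2), compute the norm of $\sum a_c\chi_{c,z}(\phi_vx)$ in $L^2(dx\,\psi_\rho(v)dv)$. It equals $\|\sum a_c\chi_{c,z}\|$, because $\phi_v$ preserves area. If we omit the last factor in \eqref{move}, the norm becomes $\|a\|$, by \eqref{planch}. By (1), applied for each $v$, the omission changes the norm by at most $\eps\delta^{-B_1}\|a\|$, where $B_1$ depends only on $B_0$ and $M$. It suffices to take $B\ge\max(B_0,B_1+1)$.
\end{proof}

By duality, under the same hypotheses every $f\in L^2(M)$ satisfies
\begin{equation}\label{dual}
\begin{gathered}
\sum_{c\in\Lambda(z,\eps)}|\langle f,\chi_{c,z}\rangle|^2\le4\|f\|^2,\\
\sum_{c\in\Lambda(z,\eps)}\big|\langle f,\chi_{c,z}(e(c^0(\gamma))-1)\rangle\big|^2\le\eps^2(R/\delta)^{2B}\|f\|^2.
\end{gathered}
\end{equation}

\subsection{The resonant mass}

For $f\in L^2(M)$ put
\[
m_\eps(z)=\sum_{c\in\Lambda(z,\eps)\setminus E}|\langle f,\chi_{c,z}\rangle|^2.
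\]

\begin{thm}\label{mass}
Let $f\in L^2(M)$ and $\nu>0$. There is $\eps>0$ such that, for almost every $r$, the set of $s\ge0$ with $m_\eps(r+ie^{-s})>\nu$ has upper density at most $\nu$.
\end{thm}

We will apply the following lemma to a potential built from the resonant classes.

\begin{lemma}\label{lln}
Let $\Phi\ge0$ be a smooth function on $\HH$ whose covariant derivatives of orders $1$, $2$ and $3$ are bounded. Then for almost every $r$,
\[
\liminf_{S\to\infty}\frac1S\int_0^S\Delta\Phi(r+ie^{-s})\,ds\ge0.
\]
\end{lemma}

\begin{proof}
In these coordinates $\Delta=\partial_s^2+\partial_s+e^{-2s}\partial_r^2$. The integral of the first two terms over $[0,S]$ is bounded below, since $\Phi\ge0$ and $\partial_s\Phi$ is bounded.

Put $X_s=e^{-2s}\partial_r^2\Phi$. The functions $e^{-js}\partial_r^j\Phi$ are bounded for $j=1,2,3$. On a unit interval $J$, integration by parts therefore gives $|\int_JX_sX_{s'}\,dr|=O(e^{-|s-s'|})$. So $S^{-1}\int_0^SX_s\,ds$ has mean square $O(1/S)$ on $J$. It tends to zero almost everywhere along $S=n^2$. Since $X$ is bounded, it does so along all $S$.
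\end{proof}

\begin{proof}[Proof of Theorem \ref{mass}]
By Lemma \ref{generic} and \eqref{dual}, the set of $f$ for which the theorem holds for all $\nu$ is closed in $L^2$. By Lemma \ref{sieve}(2), the map $f\mapsto(\langle f,\chi_{c,i}\rangle)_c$ is onto $\ell^2(\Lambda(i,\delta(i)^B))$, hence open. We may therefore assume that only finitely many of these coefficients are non-zero. We also assume $\|f\|\le1$.

Let $\delta_0$ be small, and let $A\ge10B$ satisfy $e^{-A/2}\le\delta_0^B$. The constants below do not depend on $\delta_0$ or $A$. For $c\in\Lambda\setminus E$, define the $B$-Lipschitz function
\[
d_c(z)=-\log\|c^0\|_z-B\log^+(\delta_0/\delta(z)).
\]
If $d_c(z)\ge k$, then $\|c^0\|_z\le e^{A/2-k}\delta(z)^B$. Choose a smooth convex function $\varphi$ with $\varphi=0$ on $(-\infty,A]$, with $\varphi'=1$ on $[2A,\infty)$, and with $\varphi''\le2/A$. Put
\[
\mu_c(z)=|\langle f,\chi_{c,z}\rangle|^2,\qquad\Psi(z)=\sum_{c\in\Lambda\setminus E}\mu_c(z)\varphi(d_c(z)).
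\]
Our assumption on $f$ gives $\Psi(i)<\infty$.

Suppose that $\Psi(z)<\infty$ and $d(z,z')\le1$. Only classes with $d_c(z)\ge A-B$ contribute to $\Psi(z')$, and these satisfy $\sum\mu_c(z)\le4$. Group them according to the integer part $k$ of $d_c(z)$. By \eqref{change} and \eqref{dual}, the $k$-th group satisfies
\[
\sum|\mu_c(z')-\mu_c(z)|\le Ce^{A/2-k}\le Ce^{-k/3}.
\]
On this group $\varphi(d_c(z'))\le k+1+B$. Summing over $k$, we obtain
\begin{equation}\label{freeze}
\Psi(z')=\sum_c\mu_c(z)\varphi(d_c(z'))+O(1/A).
\end{equation}
In particular $|\Psi(z')-\Psi(z)|\le C$. Thus $\Psi$ is finite everywhere, Lemma \ref{lln} applies to $\Phi=P*\Psi$, and $\Delta\Phi\le C$.

Now let $\delta(z)\ge2\delta_0$. On the unit ball about $z$ we have $d_c=-\log\|c^0\|$, and hence
\[
\Delta\varphi(d_c)\le-\varphi'(d_c)\,\Delta\log\|c^0\|+1/A.
\]
The first term on the right is never positive. Put $\eps=e^{-2A-1}$. If $\|c^0\|_z\le\eps$, then $\varphi'(d_c)=1$ on the whole ball. Integrating \eqref{freeze} against $\Delta P$, we find that
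\[
\Delta\Phi(z)\le C/A-\kappa_\eps(z)m_\eps(z)\qquad\text{when }\delta(z)\ge2\delta_0.
\]

Take $\delta_1$ and $\kappa$ from Lemma \ref{generic}, applied to $\nu/2$. Given $\nu'>0$, choose $\delta_0\le\delta_1/2$ so that $\{\delta<2\delta_0\}$ has upper density at most $\nu'$ on almost every ray. Then choose $A\ge1/\nu'$ so large that $\eps$ is smaller than the number provided by that lemma.

By Lemma \ref{lln}, on almost every ray the set where $\delta\ge\delta_1$, $\kappa_\eps\ge\kappa$ and $m_\eps>\nu$ has upper density at most $C\nu'/(\kappa\nu)$. This is at most $\nu/2$ if $\nu'$ is small.
\end{proof}

\section{Translation flows}\label{flows}

\subsection{Veech's criterion at a single scale}

\begin{lemma}\label{veech}
Given $\delta_0,\eps>0$, there are $R,\eps'>0$ with the following property. Let $\delta(z)\ge\delta_0$, let $\zeta\in E$, and let $F\in L^2(M)$ be non-zero, with
\[
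\int_{|v|_z\le R}\|F\circ\phi_v-e(\zeta\cdot v)F\|^2dv\le\eps'^2\|F\|^2.
\]
Then there is $c\in\Lambda$ with $\|c-\zeta\|_z\le\eps$ and $|\langle F,\chi_{c,z}\rangle|\ge\|F\|/2$.
\end{lemma}

\begin{proof}
Here constants depend on $\delta_0$. The Delaunay triangles belong to a compact family of non-degenerate triangles. Take $R$ larger than their diameters. Assume $\|F\|=1$ and put $\tilde F(x)=F(x)e(-\int_{\gamma_{z,x}}\zeta)$.

Any two points of a triangle are joined by a segment inside it. So the hypothesis shows that on each triangle $\tilde F$ is within $O(\eps')$ of a constant in $L^2$.

Apply the same argument to a disk of fixed small radius about the midpoint of an edge. It shows that the constants on the two sides agree up to $O(\eps')$ if the edge is dual to the tree. Otherwise they agree up to $O(\eps')$ after multiplication by $e(\zeta(\gamma))$, where $\gamma$ is the corresponding basic loop.

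Thus $\|\tilde F-b\|=O(\eps')$ for some constant $b$ with $|b|=1$, and $\zeta(\gamma)$ is within $O(\eps')$ of an integer for every basic loop. The triangulation and the tree have finitely many combinatorial types. For small $\eps'$, these integers therefore satisfy the relations among the basic loops, and they define a class $c\in\Lambda$.

The Poincar\'e dual of $c-\zeta$ is a combination of basic loops with coefficients $O(\eps')$. By \eqref{len}, $\|c-\zeta\|_z=O(\eps')$. Hence also $\|\xi_c-\zeta\|_z=O(\eps')$, and so $\|F-b\chi_{c,z}\|=O(\eps')$.
\end{proof}

Fix $f\in\KK^\perp$ with $|f|\le1$. Let $\sigma_r$ be its spectral measure for the flow $\phi_{tv_r}$, and let $\cl_r$ be the cluster function of $\sigma_r$.

\begin{lemma}\label{cluster}
Given $\delta_0,\eps,\nu>0$, there are $\eta,T_0>0$ with the following property. If $T\ge T_0$, $\tau=T\eta^{-1/2}$, $z=r+i\tau^{-2}$ and $\delta(z)\ge\delta_0$, then
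\[
\cl_r(T,\eta)\le16\,m_\eps(z)+\nu.
\]
\end{lemma}

\begin{proof}
We may assume that $\eps$ is small in terms of $\delta_0$ and $\nu$. Take $R,\eps'$ from Lemma \ref{veech}. Consider finitely many disjoint $(T,\eta)$-clusters, with centers $\omega_i$ and masses $\mu_i>0$.

Fix a smooth function $\psi$ supported in $(-1,1)$, with $0\le\psi\le1$ and $\psi=1$ on $[-\frac12,\frac12]$. Put
\[
f_i=\frac1T\int\hat\psi(t/T)e(-\omega_it)\,f\circ\phi_{tv_r}\,dt.
\]
This corresponds to the spectral multiplier $\psi(T(\omega-\omega_i))$. For $\eta\le1/4$ we therefore have
\begin{equation}\label{vert}
\mu_i/2\le\|f_i\|^2\le\mu_i,\qquad\sum_i\|f_i\circ\phi_{tv_r}-e(\omega_it)f_i\|^2\le(2\pi\eta t/T)^2.
\end{equation}

The $\omega_i$ are $1/T$-separated. The large sieve inequality, applied on consecutive intervals of length $T$, gives for every bounded function $u$
\[
\sum_i\Big|\frac1T\int\hat\psi(t/T)e(-\omega_it)u(t)\,dt\Big|^2\le\frac CT\int\frac{|u(t)|^2\,dt}{(1+|t|/T)^4}.
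\]
Hence $\sum_i|f_i|^2\le C$ almost everywhere. Using also \eqref{tri}, we get for $w=(a,0)$
\begin{equation}\label{hor}
\sum_i\|f_i\circ\phi_w-f_i\|^2\le C\big(\|f\circ\phi_w-f\|^2+|a|T\big).
\end{equation}

Put $\zeta_i=\omega_i\,dx_2$ and $D(v)^2=\sum_i\|f_i\circ\phi_v-e(\zeta_i\cdot v)f_i\|^2$. If $|v|_z\le R$, then $v=w+tv_r$, where $w=(a,0)$, $|a|\le R/\tau$ and $|t|\le R\tau$. By \eqref{tri}, the maps $\phi_v$ and $(\phi_{w/N}\phi_{tv_r/N})^N$ agree outside a set of area $CR^2/N$. So
\[
D(v)\le ND(w/N)+ND(tv_r/N)+CRN^{-1/2}.
\]
Choose $N$ large, then $\eta$ small and $T_0$ large. By \eqref{vert} and \eqref{hor}, $D$ is then as small as we wish on $\{|v|_z\le R\}$.

By Chebyshev's inequality, after discarding clusters of total mass at most $\nu/2$, we may apply Lemma \ref{veech} to every pair $(f_i,\zeta_i)$. We obtain classes $c_i\in\Lambda(z,\eps)$ with
\[
\mu_i\le8|\langle f_i,\chi_{c_i,z}\rangle|^2.
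\]
They are distinct, because $\|\zeta_i-\zeta_j\|_z=\tau|\omega_i-\omega_j|\ge2$.

By \eqref{move} and \eqref{dual},
\[
\langle f\circ\phi_{tv_r},\chi_{c_i,z}\rangle=e(t\,\xi_{c_i}\cdot v_r)\langle f,\chi_{c_i,z}\rangle+\rho_i(t),
\]
where $\|(\rho_i(t))_i\|\le C(\delta_0)\eps(1+|t|/\tau)^B$. Integrating in $t$ and using $0\le\psi\le1$, we conclude that
\[
\sum_i\mu_i\le16\sum_i|\langle f,\chi_{c_i,z}\rangle|^2+C(\delta_0)\eps^2.
\]
The terms with $c_i\in E$ vanish, since $f\perp\KK$. This proves the lemma.
\end{proof}

\subsection{Proof of Theorem B}

Lemma \ref{generic}, Theorem \ref{mass} and Lemma \ref{cluster} show that
\begin{equation}\label{aediff}
\sigma_r\text{ is diffuse for almost every }r.
\end{equation}
The characters form a group, so the projection onto $\KK$ is a conditional expectation. Bounded functions are therefore dense in $\KK^\perp$. Apply \eqref{aediff} to a sequence of them with dense span, and use Corollary \ref{thin}. Every non-horizontal directional flow is a constant time change of some $\phi_{tv_r}$, so the theorem follows. \qed

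\section{Exclusion of prescribed times}\label{times}

We prove the following form of Theorem C.

\begin{thm}\label{presc}
There is $\vartheta=\vartheta(g)>0$ such that the following holds. Let $\varrho$ be a positive Lipschitz function on $[-1,1]$, and let $\sum t_k^{-\vartheta}<\infty$. Then for almost every $r\in[-1,1]$ and every $f\in\KK^\perp$, we have $f\circ\phi_{t_k\varrho(r)v_r}\to0$ weakly.
\end{thm}

Put $Q=20g$ and $a=Q^{-2g-2}$. By Lemma \ref{generic}, we can fix $\delta_0$ so that $\{\delta<10\delta_0\}$ has upper density less than $a/2$ on almost every ray. In this section constants may depend on $\delta_0$ and $\varrho$.

Let $t$ be large and put $S=\lfloor\log_2t\rfloor$. For an integer $j\in[aS,2S/Q]$, a {\it window of depth $j$} is a dyadic interval $W\subset[-1,1]$ of length $\tau^{-2}$, where $\tau=2^{S-j}$. Let $r_W$ be its left endpoint. We write $z_W=r_W+i\tau^{-2}$ and $\|\cdot\|_W=\|\cdot\|_{z_W}$. The window is {\it thick} if $\delta(z_W)\ge\delta_0$.

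\subsection{Linear relations among periods}

The class $\alpha_W=\tau(dx_1-r_W\,dx_2)$ has norm one at $z_W$. Put
\[
\RR(W)=\{\gamma\in H_1(M,\Z):\|\gamma\|_W\le4^j,\ |dx_2(\gamma)|\le1\},
\]
and let $L(W)$ be the real span of $\RR(W)$. We call $W$ {\it degenerate} if $|\alpha_W(\gamma)|>2^{-j/10}\|\gamma\|_W$ for some $\gamma\in\RR(W)$.

Suppose that $W\subset W'$ have depths $j<j'$, and put $R=(j'-j)\log4$. Then $R\le d(z_W,z_{W'})\le R+1$. It follows that $\RR(W)\subset\RR(W')$.

The next lemma follows the covolume of a sublattice, as in the non-divergence estimates of \cite{KM}.

\begin{lemma}\label{relations}
Let $t$ be large, let $W'$ be a thick degenerate window of depth $j'$, and let $j\le j'/(10g)$. Among the windows $W\subset W'$ of depth $j$, the proportion with $L(W)=L(W')$ is at most $C2^{-j'/(800g^2)}$.
\end{lemma}

\begin{proof}
Let $w$ be the exterior product of a basis of the lattice $L(W')\cap H_1(M,\Z)$. Let $u=\iota_{\alpha_{W'}}w$ be its contraction with $\alpha_{W'}$. Thickness and Minkowski's theorem give $\|w\|_{W'}\ge1/C$. Degeneracy then gives $\|u\|_{W'}\ge2^{-j'/10}/C$.

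Suppose that $L(W)=L(W')$. Then a non-zero integer multiple of $w$ is a product of elements of $\RR(W)$. Hence $\|w\|_W$ and $\|\iota_{dx_2}w\|_W$ are at most $2g\cdot4^{2gj}\le C2^{0.4j'}$. We also have
\[
2^{j'-j}u=\iota_{\alpha_W}w+\tau(r_W-r_{W'})\,\iota_{dx_2}w,\qquad\tau|r_W-r_{W'}|\le1,
\]
where $\tau=2^{S-j}$. So $\|u\|_W\le C2^{-j'/2}$. For large $t$ this implies
\begin{equation}\label{drop}
\|u\|_W\le2^{-j'/10}\|u\|_{W'}.
\end{equation}

It remains to count the windows that satisfy \eqref{drop}. The function $\log\|u\|_z$ is subharmonic and $g$-Lipschitz. For $b>0$, the function $F(z)=\|u\|_z^{-b}$ therefore satisfies $\Delta F\le b^2g^2F$. Let $\bar F(\rho)$ be its mean on the circle of radius $\rho$ about $z_{W'}$. Then
\[
(\bar F'\sinh\rho)'\le b^2g^2\bar F\sinh\rho,
\]
so $\bar F'(\rho)\le b^2g^2\max_{[0,\rho]}\bar F$. This gives $\bar F(\rho)\le e^{b^2g^2\rho}F(z_{W'})$.

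There are $e^R$ points $z_W$. They are uniformly separated and lie at distance $R+O(1)$ from $z_{W'}$. So the mean of $F(z_W)$ is at most $C4^{b^2g^2j'}F(z_{W'})$. By Markov's inequality, \eqref{drop} holds for a proportion at most $C2^{(2b^2g^2-b/10)j'}$. Take $b=1/(40g^2)$.
\end{proof}

\subsection{Correlations inside a window}

Fix $f\in\KK^\perp$ and a continuous function $h$, both bounded by one. Fix also $0<\ell<\delta_0/100$. We say that $r_0$ is {\it sparse at level $\tau$} if, whenever $\|G\|\le1$, the set
\[
\{u\in[-\tau,\tau]:|\langle f\circ\phi_{uv_{r_0}},G\rangle|\ge\ell^2\}
\]
is covered by at most $\tau^{a/20}$ unit intervals. By \eqref{aediff} and Theorem \ref{crit}, almost every $r_0$ is sparse at all large levels.

\begin{lemma}\label{window}
Let $t$ be large. Let $W$ be a thick non-degenerate window of depth $j$, containing a point $r_0$ that is sparse at level $\tau=2^{S-j}$. Then
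\[
|\langle f\circ\phi_{t\varrho(r)v_r},h\rangle|\le C\ell
\]
for all $r\in W$ outside a set of measure at most $C(\ell)2^{-j/20}|W|$.
\end{lemma}

\begin{proof}
Fix, independently of $t$, a continuous $f_1$ with $|f_1|\le1$ and $\|f-f_1\|\le\ell^2$. Put $z=r_0+i\tau^{-2}$.

Remove from $M_z$ the $10\ell$-neighborhood of the cone points, which has area $O(\ell^2)$. Partition the rest into at most $C(\ell)$ sets $A_i$, each within distance $\ell^2$ of a point $p_i\in A_i$. The disk of radius $10\ell$ about $p_i$ is flat and embedded.

Put $t_r=t\varrho(r)$ and $y=y(x,r)=\phi_{t_rv_r}x$. By the invariance of area,
\begin{equation}\label{avg}
\langle f_1\circ\phi_{t_rv_r},h\rangle=\int_M\frac1{\ell\tau}\int_0^{\ell\tau}f_1(\phi_{sv_r}y)\,\overline{h(\phi_{sv_r}x)}\,ds\,dx.
\end{equation}
Suppose that $x\in A_i$ and $y\in A_k$. Let $b_x$ and $b_y$ be the $x_2$-coordinates of $x-p_i$ and $y-p_k$. Both are at most $\ell^2\tau$ in modulus. Put $u=u(x,r)=b_y-b_x$.

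For $0\le s\le\ell\tau$, the points $\phi_{sv_r}x$ and $\phi_{(s+b_x)v_{r_0}}p_i$ lie in the disk about $p_i$. They are joined by a horizontal segment whose length {\it in $M$} is $O(1/\tau)$. The same holds for $y$. By uniform continuity, for large $t$ the inner average in \eqref{avg} is
\[
\frac1{\ell\tau}\int_0^{\ell\tau}f_1(\phi_{(s+u)v_{r_0}}p_k)\,\overline{h(\phi_{sv_{r_0}}p_i)}\,ds+O(\ell).
\]

Define $G_{ik}$ by
\[
G_{ik}\big(p_k+sv_{r_0}+(w,0)\big)=\ell^{-1}h(\phi_{sv_{r_0}}p_i),\qquad0\le s\le\ell\tau,\quad0\le w\le\ell/\tau,
\]
and $G_{ik}=0$ elsewhere. Then $\|G_{ik}\|\le1$. Using uniform continuity again, and then replacing $f_1$ by $f$, we see that the inner average is
\[
\ell^{-1}\langle f\circ\phi_{uv_{r_0}},G_{ik}\rangle+O(\ell).
\]
This is $O(\ell)$ unless $u$ lies in a set $Z_{ik}$, independent of $x$ and $r$, which is covered by $\tau^{a/20}\le2^{j/20}$ unit intervals. Thus
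\begin{equation}\label{badx}
|\langle f\circ\phi_{t_rv_r},h\rangle|\le C\ell+\sum_{i,k}\area\{x\in A_i:y\in A_k,\ u(x,r)\in Z_{ik}\}.
\end{equation}

Now fix $x$. Suppose that $r,r'\in W$ give endpoints in the same $A_k$, and that $|u(x,r)-u(x,r')|\le1/2$. The two trajectories and the short segment between their endpoints form a closed curve $\gamma$.

We have $|t_r-t_{r'}|\le Ct\tau^{-2}\le1/2$, so $|dx_2(\gamma)|\le1$. By \eqref{len}, $\|\gamma\|_W\le C2^j\le4^j$. Hence $\gamma\in\RR(W)$, and non-degeneracy gives $|\alpha_W(\gamma)|\le C2^{0.9j}$. On the other hand,
\[
\alpha_W(\gamma)=\tau t_r(r-r')+O(1),\qquad\tau t_r|W|\ge2^j/C.
\]
Therefore $|r-r'|\le C2^{-j/10}|W|$.

It follows that the mean over $r\in W$ of the sum in \eqref{badx} is at most $C(\ell)2^{j/20}2^{-j/10}$. Markov's inequality finishes the proof.
\end{proof}

\subsection{Proof of Theorem C}

We first prove Theorem \ref{presc}, with $\vartheta=a/(1000g^2)$. Let $\mathcal E_t$ be the union of the exceptional windows of Lemma \ref{relations} and the exceptional sets of Lemma \ref{window}, over all depths. For large $t$,
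\[
|\mathcal E_t|\le C(\ell)S^22^{-aS/(800g^2)}\le t^{-\vartheta}.
\]

Take a typical $r$ and a large $t$ with $r\notin\mathcal E_t$. By the choice of $\delta_0$, for each $k=1,\dots,2g+2$ there is a thick window $W_k\ni r$ of depth $j_k\in[Q^{-k}S,2Q^{-k}S]$. Then $j_{k+1}\le j_k/(10g)$.

The $2g+2$ subspaces $L(W_k)$ are nested, so $L(W_{k+1})=L(W_k)$ for some $k$. Since $r\notin\mathcal E_t$, the window $W_k$ is not degenerate. It contains a sparse point, namely $r$. Hence
\[
|\langle f\circ\phi_{t\varrho(r)v_r},h\rangle|\le C\ell.
\]

By the Borel--Cantelli lemma, for almost every $r$ this inequality holds at all but finitely many of the prescribed times. Let $\ell$, $f$ and $h$ range over suitable countable sets. This proves Theorem \ref{presc}.

For Theorem C, take $\varrho(r)=(1+r^2)^{-1/2}$ and apply the result to the four rotations of $M$ by multiples of $\pi/2$. \qed

\section{Interval exchange transformations}\label{iets}

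We recall the standard facts that we need; see \cite{V1}, \cite{V2}, \cite{Y}, \cite{Z}. The translation vector of $\T_\lambda$ is $\Omega\lambda$, for an antisymmetric integer matrix $\Omega$. Its image $H(\pi)$ has dimension $2g$.

A {\it suspension vector} is a vector $\y\in\R^d$ with $\sum_{i\le k}\y_i>0>\sum_{\pi(i)\le k}\y_i$ for $1\le k<d$. It defines a surface $M(\lambda,\y)$ of genus $g$. The vertical flow on this surface is the special flow over $\T_\lambda$ with roof $-\Omega\y$.

After $n$ steps of Rauzy induction we have a subinterval $I^{(n)}$, a permutation $\pi^{(n)}$ and a matrix $B_n\in\mathrm{GL}(d,\Z)$. They satisfy
\[
\lambda=B_n^*\lambda^{(n)},\qquad\y=B_n^*\y^{(n)},\qquad\Omega^{(n)}=B_n\Omega B_n^*.
\]
The vector of return times to $I^{(n)}$ is $B_n\one$, where $\one=(1,\dots,1)$.

\subsection{The case $\one\in H(\pi)$}

The reduction below, from lines of i.e.t.'s to horocycles, goes back to Minsky and Weiss \cite{MW}.

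\begin{thm}\label{ietH}
Let $g\ge2$ and $\one\in H(\pi)$. Then the conclusion of Theorem A holds. Moreover, if the positive integers $n_k$ satisfy $\sum n_k^{-\vartheta(g)}<\infty$, then $\T_\lambda$ is mixing along $(n_k)$ for almost every $\lambda$.
\end{thm}

\begin{proof}
Fix $\y$ with $-\Omega\y=\one$. We first show that, for almost every $\lambda$, some $\y^{(n)}$ is a suspension vector. Choose a typical suspension vector $\y'$, scaled so that $\langle\lambda,\Omega(\y-\y')\rangle=0$.

The top exponent of the Zorich cocycle is simple, $\lambda^{(n)}$ contracts at that rate, and the pairing $\langle\lambda,\Omega\y\rangle$ is invariant. So the vectors that grow more slowly than the top rate are exactly those that pair to zero with $\lambda$. Hence $|\y^{(n)}-\y'^{(n)}|=o(|\y'^{(n)}|)$ along Zorich times. By recurrence, the direction of $\y'^{(n)}$ returns infinitely often to a compact subset of the open cone of suspension vectors. This proves the assertion.

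For such an $n$, put $M=M(\lambda^{(n)},\y^{(n)})$. If $r$ is small, then $\lambda-r\y$ has the same first $n$ Rauzy steps as $\lambda$. Shearing $M$ shows that the flow $\phi_{tv_r}$ is the special flow over $\T_{\lambda-r\y}$ with roof one.

The first return loops generate $H_1(M,\Z)$. On them the periods of $dx_1$ and $dx_2$ are $-B_n\Omega\lambda$ and $B_n\one$. Since $g\ge2$, a typical $\Omega\lambda$ lies in no rational plane, and so $\Lambda\cap E=\Z\,dx_2$. Thus $\KK$ consists of the functions of the height in the special flow. Functions of the base point with mean zero lie in $\KK^\perp$, and their correlations at integer times are those of $\T_{\lambda-r\y}$.

Normalize the area by a horizontal dilation. Theorem B, and Theorem \ref{presc} with $\varrho=1$, now give both conclusions for $\T_{\lambda-r\y}$, for almost every small $r$. Both conclusions are Borel conditions on the length vector; for the first, see the proof of Corollary \ref{thin}. Fubini's theorem on the lines parallel to $\y$ completes the proof.
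\end{proof}

\subsection{The case $\one\notin H(\pi)$}

Here we use the relation on which Veech's proof of weak mixing rests. The space $H(\pi)^\perp$ is spanned by a finite family of vectors whose entries, and whose sums of entries, lie in $\{0,\pm1\}$. The matrix $B_n^*$ maps the family of $\pi^{(n)}$ onto that of $\pi$ \cite{V2}. So if $\one\notin H(\pi)$, the return times $q_j=(B_n\one)_j$ satisfy
\begin{equation}\label{typeW}
\sum_jb_jq_j=1\quad\text{for some }b_j\in\{0,\pm1\}.
\end{equation}

\begin{thm}\label{ietW}
Let $\one\notin H(\pi)$. For almost every $\lambda$, every function $f$ of mean zero with $|f|\le1$ has a diffuse spectral measure for $\T=\T_\lambda$.
\end{thm}

\begin{proof}
Normalize $I=[0,1)$, and read translations modulo one. Fix $\nu>0$. For almost every $\lambda$ there is $c_0>0$ such that, for a set of values of $\log N$ of lower density at least $1-\nu$, some Rauzy time $n$ has the following properties:
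\begin{enumerate}
\item $|I^{(n)}|\le1/N$, and the exchanged subintervals satisfy $|I^{(n)}_j|\ge c_0/N$;
\item $c_0N\le q_j\le N/c_0$ for all $j$;
\item $\T^k$ is a translation on $I^{(n)}$ for $0\le k<c_0N$.
\end{enumerate}
To see this, take a typical suspension vector $\y$, and let $n$ be the first time with $|I^{(n)}|\le1/N$. By the ergodic theorem for the zippered rectangles flow, $(N\lambda^{(n)},\y^{(n)}/N)$ lies in a fixed compact set with the required frequency. The interval $I^{(n)}$ then flows upward for a time comparable to $N$ without meeting a singularity. Flow times are comparable to numbers of iterates, so (1)--(3) follow.

By ergodicity, we can choose $\eps>0$ so that the spectral measure gives mass at most $\nu$ to the complement of $[2\eps,1-2\eps]$. Let $N$ be as above and put $T=N\eta^{1/2}$. It suffices to show that, for small $\eta$ and large $N$, disjoint $(T,\eta)$-clusters with centers $\omega_i\in[\eps,1-\eps]$ have total mass at most $\nu$.

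Define $f_i$ as in Lemma \ref{cluster}, with a sum over $t\in\Z$ in place of the integral. We have $\T^k(x+a)=\T^k(x)+a$ outside a set of measure $O(|ka|)$. So the proofs of \eqref{vert} and \eqref{hor} apply. They show that
\[
\sum_i\|f_i(\cdot+a)-f_i\|^2\quad\text{and}\quad\sum_i\|f_i\circ\T^k-e(k\omega_i)f_i\|^2
\]
are as small as we wish, uniformly for $|a|\le1/N$ and $0\le k\le N/c_0$.

Put $A_j=\bigcup_{0\le k<c_0N}\T^kI_j^{(n)}$. By (3), the map $\T^{q_j}$ acts on $A_j$ as the translation by a single number $a_j$, with $|a_j|\le1/N$. By (1)--(3), for each $j$ the interval $I$ is covered by a number of sets $\T^k(A_j+a)$ that is bounded in terms of $c_0$, with $a$ and $k$ in the ranges above.

Only boundedly many values of $a$ and $k$ have appeared, including the $a_j$ and $q_j$. Given $\eps'>0$, we may therefore discard clusters of total mass at most $\nu$, so that for each of these values the remaining $f_i$ satisfy
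\[
\|f_i(\cdot+a)-f_i\|\le\eps'\|f_i\|,\qquad\|f_i\circ\T^k-e(k\omega_i)f_i\|\le\eps'\|f_i\|.
\]
If $\eps'$ is small, the covering gives $\|f_i\|_{L^2(A_j)}\ge c_1\|f_i\|$, where $c_1>0$ depends only on $c_0$. Comparing $\T^{q_j}$ with the translation by $a_j$ on $A_j$, we get $|e(q_j\omega_i)-1|\le2\eps'/c_1$ whenever $f_i\ne0$.

By \eqref{typeW}, $|e(\omega_i)-1|\le2d\eps'/c_1$. For small $\eps'$ this contradicts $\omega_i\in[\eps,1-\eps]$. So no cluster of positive mass remains.
\end{proof}

\subsection{Proof of Theorem A}

If $\one\notin H(\pi)$, apply Theorem \ref{ietW} and Corollary \ref{thin}. If $\one\in H(\pi)$ and $g\ge2$, apply Theorem \ref{ietH}.

Finally, suppose that $\one\in H(\pi)$ and $g=1$. The first part of the proof of Theorem \ref{ietH} shows that, for almost every $\lambda$, the special flow over $\T_\lambda$ with roof one is a linear flow on a torus. Then $\T_\lambda$ has discrete spectrum. By \cite[Theorem A]{AF} this forces $\pi$ to be a rotation, which we have excluded. \qed

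\begin{thebibliography}{EMM}

\bibitem[ACF]{ACF} F. Arana-Herrera, J. Chaika, G. Forni, Weak mixing in rational billiards, arXiv:2410.11117.

\bibitem[AD]{AD} A. Avila, V. Delecroix, Weak mixing directions in non-arithmetic Veech surfaces, J. Amer. Math. Soc. 29 (2016).

\bibitem[AF]{AF} A. Avila, G. Forni, Weak mixing for interval exchange transformations and translation flows, Ann. of Math. 165 (2007).

\bibitem[AFS]{AFS} A. Avila, G. Forni, P. Safaee, Quantitative weak mixing for interval exchange transformations, Geom. Funct. Anal. 33 (2023).

\bibitem[BH]{BH} J. Blum, D. Hanson, On the mean ergodic theorem for subsequences, Bull. Amer. Math. Soc. 66 (1960).

\bibitem[BS]{BS} A. Bufetov, B. Solomyak, H\"older regularity for the spectrum of translation flows, J. \'Ec. polytech. Math. 8 (2021).

\bibitem[CE]{CE} J. Chaika, A. Eskin, Every flat surface is Birkhoff and Oseledets generic in almost every direction, J. Mod. Dyn. 9 (2015).

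\bibitem[CH]{CH} J. Chaika, P. Hubert, Circle averages and disjointness in typical translation surfaces on every Teichm\"uller disc, arXiv:1510.05955.

\bibitem[DJ]{DJ} S. Dyatlov, L. Jin, Dolgopyat's method and the fractal uncertainty principle, Anal. PDE 11 (2018).

\bibitem[EFW]{EFW} A. Eskin, S. Filip, A. Wright, The algebraic hull of the Kontsevich--Zorich cocycle, Ann. of Math. 188 (2018).

\bibitem[EM]{EM} A. Eskin, M. Mirzakhani, Invariant and stationary measures for the $\mathrm{SL}(2,\R)$ action on moduli space, Publ. Math. IH\'ES 127 (2018).

\bibitem[EMM]{EMM} A. Eskin, M. Mirzakhani, A. Mohammadi, Isolation, equidistribution, and orbit closures for the $\mathrm{SL}(2,\R)$ action on moduli space, Ann. of Math. 182 (2015).

\bibitem[F1]{F1} G. Forni, Deviation of ergodic averages for area-preserving flows on surfaces of higher genus, Ann. of Math. 155 (2002).

\bibitem[F2]{F2} G. Forni, Twisted translation flows and effective weak mixing, J. Eur. Math. Soc. 24 (2022).

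\bibitem[FM]{FM} G. Forni, C. Matheus, Introduction to Teichm\"uller theory and its applications to dynamics of interval exchange transformations, flows on surfaces and billiards, J. Mod. Dyn. 8 (2014).

\bibitem[H]{H} B. Host, Mixing of all orders and pairwise independent joinings of systems with singular spectrum, Israel J. Math. 76 (1991).

\bibitem[Ka]{Ka} A. Katok, Interval exchange transformations and some special flows are not mixing, Israel J. Math. 35 (1980).

\bibitem[KS]{KS} A. Katok, A. Stepin, Approximations in ergodic theory, Uspekhi Mat. Nauk 22 (1967).

\bibitem[Kh]{Kh} O. Khalil, Exponential mixing via additive combinatorics, arXiv:2305.00527.

\bibitem[KM]{KM} D. Kleinbock, G. Margulis, Flows on homogeneous spaces and Diophantine approximation on manifolds, Ann. of Math. 148 (1998).

\bibitem[M]{M} H. Masur, Interval exchange transformations and measured foliations, Ann. of Math. 115 (1982).

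\bibitem[MS]{MS} H. Masur, J. Smillie, Hausdorff dimension of sets of nonergodic measured foliations, Ann. of Math. 134 (1991).

\bibitem[MW]{MW} Y. Minsky, B. Weiss, Cohomology classes represented by measured foliations, and Mahler's question for interval exchanges, Ann. Sci. \'Ec. Norm. Sup\'er. 47 (2014).

\bibitem[PP]{PP} J. Park, K. Park, Size of exceptional sets in weakly mixing systems, arXiv:2301.09786.

\bibitem[Ts]{Ts} M. Tsujii, On the Fourier transforms of self-similar measures, Dyn. Syst. 30 (2015).

\bibitem[V1]{V1} W. Veech, Gauss measures for transformations on the space of interval exchange maps, Ann. of Math. 115 (1982).

\bibitem[V2]{V2} W. Veech, The metric theory of interval exchange transformations I, Amer. J. Math. 106 (1984).

\bibitem[W]{W} A. Wright, The field of definition of affine invariant submanifolds of the moduli space of abelian differentials, Geom. Topol. 18 (2014).

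\bibitem[Y]{Y} J.-C. Yoccoz, Interval exchange maps and translation surfaces, Clay Math. Proc. 10 (2010).

\bibitem[Z]{Z} A. Zorich, Finite Gauss measure on the space of interval exchange transformations. Lyapunov exponents, Ann. Inst. Fourier 46 (1996).

\end{thebibliography}

\end{document}
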